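\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\title{Random unitary circuits and the entanglement membrane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the von Neumann entropy in a one-dimensional brickwork circuit of independent Haar-random gates, at a fixed local dimension $d\geq 2$. We prove the membrane formula conjectured by Nahum-Ruhman-Vijay-Haah and Jonay-Huse-Nahum. There is a deterministic convex line tension $\cE$ such that, to leading order and until it saturates, the entropy across a cut evolves by
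$$
S(x,t)=\min_y\Big\{S(y,0)+t\,\cE\Big(\frac{x-y}{t}\Big)\Big\}.
$$
This holds for every initial state with concentrated entanglement spectra, and it extends to unions of intervals and to operator entanglement. In particular, the entanglement velocity exists and is the same for all product states.

We also show that $\cE(v)=|v|$ precisely when $|v|$ is at least the butterfly velocity $(d^2-1)/(d^2+1)$.
\end{abstract}

\section{Introduction}

A \emph{random unitary circuit} is the standard minimal model of a chaotic quantum system with local interactions; see~\cite{FKNV,Cha} for reviews. In one dimension it acts on a chain $\Lambda=\{1,\dots,n\}$ with a copy of $\mathbb{C}^d$ at each site. At time $s=1,2,\dots$ one applies a \emph{gate}, that is, a Haar-distributed element of $U(d^2)$, to every pair of sites $(i,i+1)$ with $i\equiv s \pmod 2$. All gates are independent, and $U_t$ denotes the product of the first $t$ layers. The basic observable is the \emph{entanglement entropy} $-\tr\rho\log\rho$, where $\rho$ is the restriction of the evolved state $U_t\psi$ to a set of sites. Throughout, $\log$ is the logarithm in base $d$.

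Nahum-Ruhman-Vijay-Haah~\cite{NRVH} proposed that the entropy, as a function of the position of the cut, grows like an interface in the Kardar-Parisi-Zhang (KPZ) class. Equivalently, it should behave like the energy of an optimal curve, or \emph{membrane}, that cuts the circuit in two. Jonay-Huse-Nahum~\cite{JHN} formulated the corresponding law of large numbers. Measure space, time and entropy in units of $n$, and let $s(y)$ be the initial entropy across the cut at $y$. They predicted that the entropy across $x$ at time $\tau$ is
\begin{equation}\label{eqIntro}
\min\Big\{x,\ 1-x,\ \min_{0\leq y\leq 1}\Big[s(y)+\tau\,\cE\Big(\frac{x-y}{\tau}\Big)\Big]\Big\},
\end{equation}
where the \emph{line tension} $\cE$ does not depend on the initial state and also governs the entanglement of the operator $U_t$ itself. This picture has since become a common description of entanglement in chaotic systems~\cite{Mez,ZN20}.

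Several neighboring problems have been solved. The limit $d\to\infty$ was treated in~\cite{NRVH}, and minimal cut formulas are known for random tensor networks of large bond dimension~\cite{Hay,CLPWW}. Exact results exist for dual-unitary gates and some of their relatives~\cite{PBCP,RRC}. For Haar gates at fixed $d$, the average of $\tr\rho^2$ was computed by Nahum-Vijay-Haah~\cite{NVH} and von Keyserlingk-Rakovszky-Pollmann-Sondhi~\cite{KRPS}. This bounds the entropy from below, but the bound is not expected to be sharp. Zhou-Nahum~\cite{ZN19} derived membranes for the R\'enyi entropies of integer index by the replica method. For the von Neumann entropy at fixed $d$, as far as we know, it had not been proved even that the entropy generated from a product state, divided by $t$, has a limit.

In this paper we prove \eqref{eqIntro} for every $d\geq2$. More generally, we show that the entropy of a finite union of intervals $A$ at time $\tau n$, divided by $n$, converges in probability to
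\begin{equation}\label{eqIntro2}
\inf_B\{s(B)+\cM_\tau(B,A)\}.
\end{equation}
Here $s(B)$ is the initial entropy of $B$, and $\cM_\tau(B,A)$ is the least energy of the boundary of a space-time region with bottom $B$ and top $A$. The only assumption on the initial state is that its entanglement spectra concentrate on the exponential scale. Without that assumption we obtain upper and lower bounds of the form \eqref{eqIntro2}. The precise statements are Theorems~\ref{ThmOperator} and~\ref{ThmMain} and Corollary~\ref{CorCut}.

These results are laws of large numbers. We do not obtain a rate of convergence or a closed formula for $\cE$. The KPZ fluctuations predicted in~\cite{NRVH} and the R\'enyi entropies of index other than one are not treated here.

As an example, start a long chain of qubits in any product state. The entropy across a cut in the bulk, divided by $t$, then converges to the constant $v_E=\cE(0)$, which lies between $\log_2(5/4)$ and $3/5$. The upper bound comes from Theorem~\ref{ThmButterfly}, which identifies the speed at which $\cE(v)$ meets $|v|$ with the speed of operator spreading, as predicted in~\cite{JHN}.

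The strategy has parallels with the work of Borodin-Bufetov-Ferrari~\cite{BBF} on the totally asymmetric simple exclusion process (TASEP) with a moving wall. They use the \emph{color-position symmetry} of~\cite{AHR,BB} to turn the wall into a barrier for a process that does not depend on the wall. They then control that process by following \emph{backwards paths}~\cite{Fer} and comparing with a stationary TASEP. Both steps have counterparts for circuits.

The role of the configuration in which every particle has its own color is played by the state in which every site is maximally entangled with its own reference site. For this state the symmetry is an elementary identity: a circuit acting on the positions may be replaced by the time-reversed, transposed circuit acting on the colors. We use it to move the initial state, together with a thin slab of the first layers, to the color side. Averaging over that slab alone, with the rest of the circuit frozen, turns the initial state into a barrier in a variational formula.

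The average over the slab is governed by a classical particle system. Its backwards paths show that a given initial configuration can be replaced by a locally stationary one at a small exponential cost. This yields a min-plus composition law, like the one satisfied by the TASEP, except that the minimum runs over all subsets of the chain. A separation of scales then reduces arbitrary subsets to isolated cuts.

One further idea is borrowed from quantum information theory. To pass from second moments to the von Neumann entropy, we split the state by inclusion-exclusion and truncate each term separately, as in the multipartite arguments of Colomer-Winter~\cite{CW} and Cheng-Gao-Berta~\cite{CGB}.

Section~\ref{SectPaths} deals with the particle system and its backwards paths. Section~\ref{SectRelation} contains the two variational inequalities. The membrane formula is stated and proved in Section~\ref{SectLimit}, and Section~\ref{SectButterfly} concerns the butterfly velocity. The standard facts that we use are collected in the appendix.

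\section{Comparison with the stationary string process}\label{SectPaths}

A \emph{letter} is one of the $d^2$ Weyl matrices (for $d=2$, the Pauli matrices up to phases). A \emph{string} is a tensor product of letters over $\Lambda$. Its support $\supp P$ is the set of sites whose letter is not the identity, and $P\subset B$ means $\supp P\subset B$. Strings form an orthogonal basis of operators, so we may define
\begin{equation}
UPU^*=\sum_Q c_U(P,Q)\,Q,\qquad p_t(P,Q)=\E|c_{U_t}(P,Q)|^2 .
\end{equation}
By Lemma~\ref{LemStrings}, $p_t$ is the transition kernel of a Markov chain for which the uniform measure is stationary.

The \emph{cut} $i\in\{0,\dots,n\}$ lies between the sites $i$ and $i+1$. A \emph{wall} of $A\subset\Lambda$ is a cut $i\in\{1,\dots,n-1\}$ with exactly one adjacent site in $A$, and $N(A)$ is the number of walls. We need two estimates.
\begin{itemize}
\item Lemma~\ref{LemAveraged} bounds $p_t(P,Q)$ on average over the strings in two given sets.
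\item Proposition~\ref{PropComparison} gives almost the same bound for individual strings.
\end{itemize}

\subsection{The backwards paths}
Attach to each gate an independent \emph{mark}, uniform among the $d^4-1$ pairs of letters other than the pair of identities. If both input letters of a gate are identities, the gate leaves them alone. Otherwise it replaces them by its mark. This couples the chains started from all strings. Let $F(P)$ be the string at time $t$ started from $P$.

Given a set $Z\subset\Lambda$ at time $t$, evolve it backwards in time as follows. At a gate on $(i,i+1)$, add both sites to $Z$ if the mark has a non-identity letter at a site of $Z$, and remove both otherwise. The output of the gate has support meeting the old set if and only if its input has support meeting the new set. Hence, if $Z_0$ is the set reached at time $0$,
\begin{equation}\label{eqDuality}
\supp F(P)\cap Z\neq\emptyset\quad\Longleftrightarrow\quad\supp P\cap Z_0\neq\emptyset .
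\end{equation}

Only gates that sit on a wall of the current set change it. Such a gate moves the wall by one step, outwards with probability $d^2/(d^2+1)$ and inwards otherwise. The outward drift is the \emph{butterfly velocity}
\begin{equation}
v_B=\frac{d^2-1}{d^2+1}\geq\frac35 .
\end{equation}
Apart from a possible pause in the first layer it meets, a wall moves in every layer until it reaches the cut $0$ or $n$, or until it meets another wall and both disappear.

The step of a right end of an interval depends only on the mark of the gate on which it sits. Following this rule from any cut at time $t$, and stopping only at the cuts $0$ and $n$, defines a \emph{right path}. Right paths are independent until they meet, and then they coalesce. \emph{Left paths} are defined in the same way from left ends.

\subsection{Averaged transition probabilities}
Set
\begin{equation}
z_t(B,A)=d^{-|A|-|B|}\sum_{P\subset B,\;Q\subset A}p_t(P,Q),\qquad w=\frac{d}{d^2+1},\qquad \kappa=-\log(2w)>0 .
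\end{equation}
Evolve $\Lambda\setminus A$ backwards, and let $A_0$ be the complement of the resulting set. By \eqref{eqDuality}, $F(P)\subset A$ if and only if $P\subset A_0$. Therefore
\begin{equation}\label{eqWalls}
z_t(B,A)=d^{-|A|-|B|}\,\E\, d^{2|A_0\cap B|}=\E\, d^{|A_0|-|A|-|A_0\sd B|}=\sum_\gamma w^{|\gamma|}\,d^{-|A_0\sd B|}.
\end{equation}
The sum is over the joint trajectories $\gamma$ of the walls of $A$, and $|\gamma|$ is their total number of steps. The last equality holds because a step either shrinks $A$, with weight $\frac{d^2}{d^2+1}\cdot\frac1d=w$, or enlarges it, with weight $\frac1{d^2+1}\cdot d=w$. This is the domain wall formula of~\cite{NVH,KRPS}.

\begin{lem}\label{LemAveraged}
Let $A,B\subset\Lambda$ and $t\geq1$.\\
(a) We have $z_t(B,A)\leq\big((n+1)(t+1)\big)^{N(A)}d^{-|A\sd B|}$.\\
(b) There is $D\subset\Lambda$ such that $z_t(B,A)\leq d^{-\kappa\max\{|A\sd D|,\,(t-1)N(D)\}}$.
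\end{lem}
\begin{proof}
(a) Fix the number of steps and the final displacement $\xi_j$ of each wall. There are at most $(n+1)(t+1)$ choices per wall. Since $w(d+d^{-1})=1$, the paths of a given length and displacement $\xi$ have total weight at most $d^{-|\xi|}$. The set $A\sd A_0$ is the sum modulo two of the intervals between the initial and final positions of the walls. Hence $\sum_j|\xi_j|+|A_0\sd B|\geq|A\sd B|$, and (a) follows from \eqref{eqWalls}.

(b) Since $\sum_\gamma2^{-|\gamma|}=1$, we have $z_t(B,A)\leq d^{-\kappa|\gamma|}$ for a trajectory $\gamma$ with the fewest steps. Take $D=A_0$ for that trajectory. Each step changes the set at one site, and each surviving wall makes at least $t-1$ steps.
\end{proof}

\subsection{The comparison inequality}
Divide $\Lambda$ into the $m$ \emph{blocks} $\{i:(j-1)/m<i/n\leq j/m\}$, $1\leq j\leq m$. The \emph{pattern} of a string is the union of the blocks that meet its support.

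\begin{prop}\label{PropComparison}
There is a constant $C_0$, depending only on $d$, with the following property. Fix $\theta\in(0,1)$ and $m\geq4/\theta$. For all large $n$, all $\ell\in[\theta n,n]$, and all strings $P,Q$ with patterns $I,J$,
\begin{equation}
p_\ell(P,Q)\leq d^{-|I|-|J|-|I\sd J|+C_0n/(m\theta)} .
\end{equation}
\end{prop}
\begin{proof}
Below, $c$ and $C$ are positive constants that depend only on $d$. Blocks have length at most $L=2n/m\leq\ell/2$. Let $Z(y)$ be the set at time $0$ obtained by evolving $\{y\}$ backwards from time $\ell$. It is either empty or an interval bounded by a left path and a right path. By \eqref{eqDuality}, once the marks are given, $F(P)$ is determined by the list of those $Z(y)$ that meet $\supp P$.

\emph{Localization of the end-points.} Call a left or right path \emph{slow} if it never visits the cuts $0$ and $n$ and its outward displacement is at most $\ell/4$. By Hoeffding's inequality, a given path is slow with probability at most $e^{-c\ell}$. Let $G$ be the number of cuts at which a slow path ends. Paths of the same type with distinct end-points use disjoint marks. So, for $k=\lceil C/\theta\rceil$ with $C$ large enough, and for large $n$,
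\begin{equation}\label{eqSlow}
\Pb(G\geq2k)\leq2\big((n+1)e^{-c\ell}\big)^k\leq d^{-2n}.
\end{equation}
Flag the sites $1$ and $n$ and the sites adjacent to these $G$ cuts. There are at most $2G+2$ flagged sites. Every nonempty $Z(y)$ of length at most $\ell/2$ contains one of them: if it contains neither $1$ nor $n$, then one of its two bounding paths is slow.

\emph{Comparison with a uniform string.} A \emph{gap} is a maximal interval of $\Lambda\setminus\supp P$. Call a block \emph{special} if it contains a nonempty $Z(y)$, or if it lies in $I$ and meets a gap that contains a nonempty $Z(y)$. There are at most $2G+2$ blocks of the first kind. At most $2n/\ell+2G+2$ gaps contain a nonempty $Z(y)$, and each gap meets at most two blocks of $I$. Thus, if $G<2k$, there are at most $C/\theta$ special blocks.

Suppose that a string $P'\subset I$ satisfies the following two conditions:
\begin{itemize}
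\item[(i)] it agrees with $P$ on all special blocks;
\item[(ii)] in each block of $I$, its support contains the first and the last site of $\supp P$ in that block.
\end{itemize}
We claim that $F(P')=F(P)$. Consider a nonempty $Z(y)$. If it misses $\supp P$, then all blocks of $I$ that it meets are special, so it misses $\supp P'$. If it meets $\supp P$ and lies within one block, then it meets $\supp P'$ by (i). In the remaining case it intersects every block that it meets in an initial or a final segment, so it meets $\supp P'$ by (ii). This proves the claim.

Now let $P'$ be uniform among the $d^{2|I|}$ strings in $I$, independently of the marks. Given marks with $G<2k$, conditions (i) and (ii) hold with probability at least $d^{-2LC/\theta}(3/4)^{2m}=:1/H$. Together with \eqref{eqSlow} this gives
\begin{equation}
p_\ell(P,Q)\leq H\,d^{-2|I|}\sum_{P'\subset I}p_\ell(P',Q)+d^{-2n}.
\end{equation}

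\emph{Time reversal.} The transition matrix of each gate is symmetric. Hence $p_\ell(P',Q)$ is also the probability of going from $Q$ to $P'$ when the layers are applied in reverse order. The argument above does not depend on the parity of the first layer, so it applies to $Q$ as well. We obtain
\begin{equation}
p_\ell(P,Q)\leq H^2d^{-|I|-|J|}z_\ell(I,J)+(H+1)\,d^{-2n}.
\end{equation}
To conclude, use Lemma~\ref{LemAveraged}(a) with $N(J)\leq m$, and note that $|I|+|J|+|I\sd J|=2|I\cup J|\leq2n$.
\end{proof}

\section{Relation between circuits with and without an initial state}\label{SectRelation}

We keep track of the whole entanglement spectrum through one random variable. Given a bipartite unit vector with squared Schmidt coefficients $\lambda_1\geq\lambda_2\geq\cdots$, choose an index $K$ with $\Pb(K=k)=\lambda_k$ and put $X=\log K$. If the vector is random, $\Pb$ includes its randomness as well. By Lemma~\ref{LemSchmidt}, the conditional mean of $X$ given the vector is its entanglement entropy, up to a logarithmic error.

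We allow states $\psi$ on $\Lambda\cup R\cup\bar R$, where $R$ and $\bar R$ are finite-dimensional \emph{spectators} on which the circuit does not act. For $A\subset\Lambda$, let $X_\psi(A)$ and $S_\psi(A)$ be the variable $X$ and the entropy for the bipartition of $A\cup R$ against the rest.

Let $\Lambda'$ be a copy of $\Lambda$, whose sites we call \emph{colors}, and let $\Phi=d^{-n/2}\sum_a|a\rangle\otimes|a\rangle$ be the maximally entangled state on $\Lambda'\cup\Lambda$. We define
\begin{equation}
X_t(B,A)=X_\psi(A)\quad\text{for}\quad\psi=(1\otimes U_t)\Phi,\quad R=B',\quad\bar R=\Lambda'\setminus B',
\end{equation}
where $B'$ is the copy of $B\subset\Lambda$. The corresponding entropy $S_t(B,A)$ is the \emph{operator entanglement}. Note that $0\leq X_t(B,A)\leq n$. We write $\preceq$ for stochastic domination.

\begin{lem}\label{LemBasic}
We have $X_\psi(A)\preceq X_\psi(\tilde A)+|A\sd\tilde A|$ and
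\begin{gather}
X_t(B,A)\preceq X_{\tilde t}(\tilde B,\tilde A)+|A\sd\tilde A|+|B\sd\tilde B|+2N(A)|t-\tilde t|,\label{eqLip}\\
\Pb(X_t(B,A)\leq r)\leq\big(d^{\,r}z_t(B,A)\big)^{1/2}.\label{eqPurity}
\end{gather}
\end{lem}
\begin{proof}
Moving one site across a bipartition multiplies the Schmidt rank of any vector by at most $d$. Applying a gate across it, or the inverse of a gate, multiplies the rank by at most $d^2$. The first two claims thus follow from Lemma~\ref{LemSchmidt}(a).

The expectation of $\bar P\otimes Q$ in the state $(1\otimes U)\Phi$ has modulus $|c_U(P,Q)|$. Hence the reduced state $\rho$ on $B'\cup A$ satisfies
\begin{equation}\label{eqPurityIdentity}
\E\tr\rho^2=z_t(B,A).
\end{equation}
Now \eqref{eqPurity} follows from the Cauchy-Schwarz inequality.
\end{proof}

The next two propositions express the evolution of an arbitrary state through the variables $X_t(\cdot,A)$, which do not depend on that state. In both, $\psi$ may be random, provided that it is independent of the circuit.

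\begin{prop}\label{PropUpper}
Let $t\geq2$ and $A,C\subset\Lambda$, and suppose that $X_t(C,A)\leq b$ almost surely. Then
\begin{equation}
X_{U_t\psi}(A)\preceq X_\psi(C)+X_t(C,A)+\log(1+b\ln d),
\end{equation}
where the two variables on the right are independent.
\end{prop}

\begin{prop}\label{PropLower}
Let $\theta,m,n,\ell$ be as in Proposition~\ref{PropComparison}, with $\ell$ even. Let $a_I$ and $b_J$ be real numbers indexed by unions of blocks, and suppose that
\begin{equation}
\Pb(X_\psi(I)\leq a_I)\leq\e,\qquad\Pb(X_t(J,A)\leq b_J)\leq\e\qquad\text{for all }I,J .
\end{equation}
Put $r_*=\min_{I,J}\{a_I+|I\sd J|+b_J\}-C_0n/(m\theta)$. Then for every $r$,
\begin{equation}
\Pb\big(X_{U_{\ell+t}\psi}(A)\leq r\big)\leq4^md^{(r-r_*)/2}+2\cdot16^m\e .
\end{equation}
\end{prop}

\subsection{Concatenation of cuts}
\begin{proof}[Proof of Proposition~\ref{PropUpper}]
Fix $\psi$ and $V=U_t$. Let $\psi=\sum_i\psi_i$ be the Schmidt decomposition that defines $X_\psi(C)$, with $\|\psi_i\|^2=\lambda_i$. The decomposition that defines $X_t(C,A)$ can be written as $V=\sum_jV_j$, with $d^{-n}\tr V_j^*V_{j'}=\mu_j\delta_{jj'}$ and $\mu_1\geq\mu_2\geq\cdots$. Each $V_j$ is the tensor product of a map from the sites of $C$ to those of $A$ and a map between their complements.

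Let $P$ be a uniformly random string. Each $V_jP\psi_i$ is a product vector for the bipartition of $A\cup R$ against the rest. The average of $P^*MP$ is $d^{-n}\tr M$ times the identity, so
\begin{equation}
\E_P\langle V_jP\psi_i,V_{j'}P\psi_{i'}\rangle=\lambda_i\mu_j\,\delta_{ii'}\delta_{jj'} .
\end{equation}
Put $\varphi=\sum_{ij\leq d^r}V_jP\psi_i$ and $\eta=\sum_{ij\leq d^r}\lambda_i\mu_j$. Then $\E_P\langle\varphi,VP\psi\rangle=\E_P\|\varphi\|^2=\eta$. The Schmidt rank of $\varphi$ is at most $\sum_{j\leq d^b}d^r/j\leq d^{r'}$, where $r'=r+\log(1+b\ln d)$.

Let $\pi$ be the sum of the $\lfloor d^{r'}\rfloor$ largest squared Schmidt coefficients of $VP\psi$. By Lemma~\ref{LemSchmidt}(a),
$$
\eta\leq\E_P\big[\sqrt\pi\,\|\varphi\|\big]\leq\sqrt{\eta\,\E_P\pi},
$$
so that $\E_P\pi\geq\eta$. Finally, average over $\psi$ and $V$, and use that $VP$ has the same law as $V$.
\end{proof}

\subsection{The color-position symmetry}
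For any operators $g_1,\dots,g_k$ on $\Lambda$ we have
\begin{equation}\label{eqSymmetry}
(1\otimes g_k\cdots g_1)\Phi=(g_1^{\mathsf T}\cdots g_k^{\mathsf T}\otimes1)\Phi .
\end{equation}
When the $g_i$ permute the sites, transposition is inversion; compare~\cite[Section~3.1]{BBF}. An initial state can also be imposed from the color side. Place $\psi$ on a third copy $\Lambda''$ of the chain, and let $\langle\Phi|$ denote contraction with the maximally entangled state on $\Lambda''\cup\Lambda'$. By \eqref{eqSymmetry},
\begin{equation}\label{eqStartingPoint}
VW\psi=d^n\langle\Phi|\big(\psi\otimes(1\otimes VW)\Phi\big)=d^n\langle\Phi|\big(\psi\otimes(W^{\mathsf T}\otimes V)\Phi\big).
\end{equation}
On the right, $V$ acts directly on $\Phi$, while $W$ and $\psi$ enter only through the colors.

\begin{proof}[Proof of Proposition~\ref{PropLower}]
Write $U_{\ell+t}=VW$ with $W=U_\ell$, so that $V$ has the law of $U_t$. Condition on $\psi$ and $V$. Let $\sigma$ be the reduced state of $\psi$ on the chain and $R$, and let $\omega$ be the reduced state of $(1\otimes V)\Phi$ on $\Lambda'\cup A$. By \eqref{eqStartingPoint}, the reduced state of $VW\psi$ on $A\cup R$ is
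\begin{equation}
\rho=T(\sigma,\omega):=d^{2n}\langle\Phi|\,\sigma\otimes W^{\mathsf T}\omega\bar W\,|\Phi\rangle .
\end{equation}
The map $T$ is bilinear, and it is positive when both arguments are positive. For arbitrary arguments, expanded as $\sigma=d^{-n}\sum_PP\otimes\sigma_P$ and $\omega=d^{-n}\sum_Q\bar Q\otimes\omega_Q$, we have
\begin{equation}\label{eqT}
T(\sigma,\omega)=\sum_{P,Q}c_W(P,Q)\,\sigma_P\otimes\omega_Q,\qquad\E_W\tr T(\sigma,\omega)=\tr\sigma\,\tr\omega .
\end{equation}

Let $I$ be a union of blocks. For an operator $\alpha=d^{-|I|}\sum_{P\subset I}P\otimes\alpha_P$ on $I\cup R$, define
\begin{equation}
\Theta_I\alpha=d^{-n}\sum_{P\text{ of pattern }I}P\otimes\alpha_P .
\end{equation}
By inclusion-exclusion, $\Theta_I$ is a signed sum of at most $2^m$ positive trace-preserving maps. Each of them keeps some of the blocks of $I$ and puts the rest of the chain in the maximally mixed state. If $\sigma^I$ is the marginal of $\sigma$ on $I\cup R$, then $\sigma=\sum_I\Theta_I\sigma^I$. In the same way $\omega=\sum_J\Theta_J\omega^J$, where $\omega^J$ is the marginal on $J'\cup A$.

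Split $\sigma^I=\sigma^I_++\sigma^I_-$, where $\sigma^I_+$ carries the $\lfloor d^{a_I}\rfloor$ largest eigenvalues. Then $\E\tr\sigma^I_+\leq\e$. Since the $k$-th eigenvalue is at most $1/k$, we also have $\|\sigma^I_-\|_2^2\leq d^{-a_I}$. Split $\omega^J$ likewise, using $b_J$. Now $\rho=\rho_1+\rho_2$, where
\begin{align*}
\rho_1&=\sum_{I,J}\big[T(\Theta_I\sigma^I_+,\Theta_J\omega^J)+T(\Theta_I\sigma^I_-,\Theta_J\omega^J_+)\big],\\
\rho_2&=\sum_{I,J}T(\Theta_I\sigma^I_-,\Theta_J\omega^J_-).
\end{align*}

Each of the $2\cdot4^m$ terms of $\rho_1$ is a signed sum of at most $4^m$ positive operators. By \eqref{eqT}, each of these has expected trace at most $\e$ once we also average over $\psi$ and $V$. Thus $\E\|\rho_1\|_1\leq2\cdot16^m\e$.

For $\rho_2$ we use the orthogonality of the coefficients $c_W(P,Q)$ from Lemma~\ref{LemStrings}, together with $\sum_{P\subset I}\|\alpha_P\|_2^2=d^{|I|}\|\alpha\|_2^2$. With the maximum taken over strings of patterns $I$ and $J$,
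\begin{equation}
\E_W\|T(\Theta_I\sigma^I_-,\Theta_J\omega^J_-)\|_2^2\leq d^{|I|-a_I}\,d^{|J|-b_J}\max_{P,Q}p_\ell(P,Q)\leq d^{-r_*},
\end{equation}
where the last step is Proposition~\ref{PropComparison}. Hence $\E\|\rho_2\|_2\leq4^md^{-r_*/2}$.

Every projection $\Pi$ of rank at most $d^r$ satisfies $\tr\Pi\rho\leq\|\rho_1\|_1+d^{r/2}\|\rho_2\|_2$. The proposition follows from Lemma~\ref{LemSchmidt}(a).
\end{proof}

\section{Scaling limit}\label{SectLimit}

\subsection{The line tension}\label{SectTension}
The \emph{backwards cone} of a cut $x$ at time $t$ consists of the gates on a cut $i$ in a layer $s$ with $|i-x|\leq t-s$. The gates outside the backwards cones of the walls of $A$ can be commuted to the end of the circuit, and none of them sits on a wall of $A$. Deleting them therefore does not change any Schmidt spectrum associated with $A$ at time $t$.

For even $t$ and an integer $x$, let
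\begin{equation}
Y_t(x)=X_t(\{1,\dots,y\},\{1,\dots,y+x\}),
\end{equation}
where $y$ is even and the cuts $y$ and $y+x$ are farther than $t$ from the ends of the chain. By the previous paragraph, the law of $Y_t(x)$ depends neither on $y$ nor on $n$. Since $t/2$ gates sit on the cut $y+x$, we have $Y_t(x)\leq|x|+t$.

\begin{prop}\label{PropTension}
For every $v\in\R$, the variable $Y_t(\lfloor vt\rfloor)/t$ converges in probability to a constant $\cE(v)$. The function $\cE$ is even and convex, and $|v|\leq\cE(v)\leq|v|+1$.
\end{prop}
\begin{proof}
Proposition~\ref{PropUpper}, applied to $\psi=(1\otimes U_s)\Phi$, gives for even $s,t,x$
\begin{equation}\label{eqSubadd}
Y_{s+t}(x+x')\preceq Y_s(x)+Y_t(x')+\log\big(1+(t+|x'|)\ln d\big),
\end{equation}
with independent summands. Define $\cE(v)=\liminf_t\E Y_t(\lfloor vt\rfloor)/t$. Given $\delta>0$, choose even $t_0$ and $x_0$ with $|x_0-vt_0|\leq2$ and
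$$
\E Y_{t_0}(x_0)+\log\big(1+(t_0+|x_0|)\ln d\big)+2\leq(\cE(v)+\delta)t_0 .
$$
With $k=\lfloor t/t_0\rfloor$, \eqref{eqLip} gives $Y_t(\lfloor vt\rfloor)\preceq Y_{kt_0}(kx_0)+2k+O(1)$. Iterating \eqref{eqSubadd} and applying the law of large numbers, we get
$$
\Pb\big(Y_t(\lfloor vt\rfloor)>(\cE(v)+2\delta)t\big)\to0 .
$$
The variables $Y_t(\lfloor vt\rfloor)/t$ are bounded and their means have lower limit $\cE(v)$. As $\delta$ is arbitrary, they converge to $\cE(v)$ in probability.

Convexity follows from \eqref{eqSubadd}, and evenness from reflection in the cut $y$. The lower bound follows from \eqref{eqPurity} and Lemma~\ref{LemAveraged}(a), on a chain of length $O(t)$.
\end{proof}

\subsection{The membrane formula}
A \emph{region} is a finite union of intervals $(a,b]\subset(0,1]$. Its walls are its boundary points in $(0,1)$. We write $N(C)$ for their number and $|C|$ for the length of $C$, and we set $C_n=\{i\in\Lambda:i/n\in C\}$. A time $\tau n$ is rounded up to an even integer. Changes of order one in times and walls are immaterial, by the proof of Lemma~\ref{LemBasic}.

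A \emph{membrane} from $B$ to $A$ is a finite sequence of moves that transforms the region $B$ into the region $A$. There are two kinds of moves.
\begin{itemize}
\item A \emph{jump} instantly replaces $C$ by any region $\tilde C$, at the cost $|C\sd\tilde C|$.
\item A \emph{glide} of duration $u>0$ moves the walls at constant velocities $v_i$, without their touching each other or the points $0$ and $1$, at the cost $u\sum_i\cE(v_i)$.
\end{itemize}
Let $\cM_\tau(B,A)$ be the infimum of the cost over the membranes of total duration $\tau$. Directly from the definition, and since $\cE(0)\leq1$,
\begin{equation}\label{eqM}
\cM_{\tau_1+\tau_2}(B,A)\leq\cM_{\tau_1}(B,C)+\cM_{\tau_2}(C,A),\qquad\cM_\tau(B,A)\leq|A\sd B|+\tau N(B).
\end{equation}

\begin{thm}\label{ThmOperator}
For all regions $A,B$ and all $\tau>0$, both $X_{\tau n}(B_n,A_n)/n$ and $S_{\tau n}(B_n,A_n)/n$ converge in probability to $\cM_\tau(B,A)$.
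\end{thm}

Now let $\psi_n$ be any sequence of initial states, independent of the circuit, with $\dim R\leq d^n$. For a region $B$ define
\begin{equation}
\begin{aligned}
s^-(B)&=\sup\{r:\Pb(X_{\psi_n}(B_n)\leq rn)\to0\},\\
s^+(B)&=\inf\{r:\Pb(X_{\psi_n}(B_n)\geq rn)\to0\}.
\end{aligned}
\end{equation}
If $s^-=s^+=s$, we say that $\psi_n$ has the \emph{entropy profile} $s$. In that case $S_{\psi_n}(B_n)/n\to s(B)$ in probability.

\begin{thm}\label{ThmMain}
Let $A$ be a region, let $\tau,\delta>0$, and put $\Psi_n=U_{\tau n}\psi_n$. With probability tending to one,
\begin{equation}
\inf_B\{s^-(B)+\cM_\tau(B,A)\}-\delta\leq\frac{S_{\Psi_n}(A_n)}n\leq\inf_B\{s^+(B)+\cM_\tau(B,A)\}+\delta .
\end{equation}
The same bounds hold for $X_{\Psi_n}(A_n)/n$. In particular, if $\psi_n$ has the entropy profile $s$, then $\Psi_n$ has the entropy profile \eqref{eqIntro2}.
\end{thm}
Both theorems are proved in Section~\ref{SectAsymptotics}.

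\begin{remark}
Product states, and matrix product states of bond dimension $d^{o(n)}$, have the profile $s=0$. Stabilizer states have flat spectra, so any sequence of them has a profile along a subsequence. Some concentration hypothesis is to be expected. For a superposition of two states whose label is recorded in both spectators, the entropy is the weighted average of the two entropies up to $O(1)$, whereas \eqref{eqIntro2} is an infimum.
\end{remark}

\begin{remark}
The law of the gates enters only through Lemma~\ref{LemStrings} and reflection symmetry. All results therefore hold also for uniformly random two-site Clifford gates with $d$ prime, with a possibly different $\cE$.
\end{remark}

\subsection{Special case: a single cut}
\begin{cor}\label{CorCut}
Suppose that there are no spectators.\\
(a) Assume that $X_{\psi_n}((0,y]_n)/n$ converges in probability to a constant $s(y)$ for every $y\in[0,1]$. Then, for $x\in(0,1)$, the entropy of $(0,x]_n$ at time $\tau n$, divided by $n$, converges in probability to \eqref{eqIntro}.\\
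(b) For product initial states, the entropy at time $t$ across a cut farther than $t$ from the ends of the chain, divided by $t$, converges in probability to $v_E=\cE(0)$. The convergence is uniform in the initial state.
\end{cor}
\begin{proof}
(a) We apply Theorem~\ref{ThmMain}. For the upper bound, take $B=\emptyset$ or $B=(0,1]$ with one jump, or $B=(0,y]$ with one glide. The values $y=0,1$ are covered by continuity.

For the lower bound, put $\Gamma(a)=\inf_v(\cE(v)-av)$, which is nonnegative for $|a|\leq1$. The function $\|(\xi,u)\|=\sup_{|a|\leq1}(a\xi+\Gamma(a)|u|)$ is subadditive on $\R^2$. It equals $|u|\cE(\xi/u)$ for $u\neq0$ and $|\xi|$ for $u=0$.

A membrane from $B$ to $(0,x]$ draws a graph in $[0,1]\times[0,\tau]$. Its edges are the trajectories of the walls and the horizontal segments $C\sd\tilde C$, and its cost is the total $\|\cdot\|$-length. Away from the two lateral sides, the vertices of odd degree are $(x,\tau)$ and the walls of $B$ at time $0$. So some path in the graph leads from $(x,\tau)$ to a lateral side or to a wall $(y,0)$ of $B$.

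In the first case the cost is at least $\min\{x,1-x\}$. In the second case the path costs at least $\tau\cE((x-y)/\tau)$. The horizontal projections of the remaining edges add up modulo two to a region $D$ whose walls are those of $B$ other than $y$. These edges cost at least $|D|$. Moreover, $D$ equals $B\sd(0,y]$ or $B^c\sd(0,y]$, so $s^-(B)=s^-(B^c)\geq s(y)-|D|$ by Lemma~\ref{LemBasic}. In both cases $s^-(B)$ plus the cost is at least \eqref{eqIntro}.

(b) Only the backwards cone of the cut matters, so we may take $n=4t$, $\tau=1/4$ and $x=1/2$. Part (a) applies with $s=0$ to every sequence of product states, and $\min_v\cE(v)=\cE(0)\leq1$.
\end{proof}

\subsection{Asymptotics}\label{SectAsymptotics}
By Lemma~\ref{LemSchmidt}(b), it is enough to prove the statements about the variables $X$.

\begin{proof}[Proof of Theorem~\ref{ThmMain}, given Theorem~\ref{ThmOperator}]
The upper bound follows from Proposition~\ref{PropUpper} with $C=B_n$ and $b=n$.

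For the lower bound, fix $\theta<\min\{1,\tau\}$ and $m\geq4/\theta$. Apply Proposition~\ref{PropLower} with $\ell=\theta n$, $\ell+t=\tau n$, and
$$
a_I=(s^-(I)-\delta)n,\qquad b_J=(\cM_\tau(J,A)-2\theta N(A)-\delta)n,
$$
where unions of blocks are identified with regions. There are finitely many $I$ and $J$. By Theorem~\ref{ThmOperator} and \eqref{eqLip}, we may therefore take $\e\to0$ as $n\to\infty$. Since $|I\sd J|+\cM_\tau(J,A)\geq\cM_\tau(I,A)$, with probability tending to one
$$
\frac{X_{\Psi_n}(A_n)}n\geq\inf_B\{s^-(B)+\cM_\tau(B,A)\}-2\theta N(A)-\frac{C_0}{m\theta}-3\delta .
$$
The error is made arbitrarily small by choosing $\delta$ and $\theta$ small, and then $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmOperator}]
We use Lemmas~\ref{LemSeparated}--\ref{LemScales}, which are proved below.

For the upper bound, fix a membrane from $B$ to $A$. Subdivide its glides so finely that Lemma~\ref{LemSeparated} applies to each of them. Start from $X_0(B_n,B_n)=0$, and apply Proposition~\ref{PropUpper} at each glide and Lemma~\ref{LemBasic} at each jump. This shows that $X_{\tau n}(B_n,A_n)/n$ exceeds the cost of the membrane by more than $\delta$ with vanishing probability.

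For the lower bound, take any subsequence of values of $n$. It has a further subsequence along which the law of $X_{\tau n}(B_n,A_n)/n$ converges for all rational $\tau$ and all regions with rational walls. By \eqref{eqLip}, the law then converges for all $\tau,B,A$. Let
\begin{equation}\label{eqf}
f_\tau(B,A)=\text{the smallest point of the support of the limit law}.
\end{equation}
This number lies in $[0,1]$. By Lemmas~\ref{LemProperties} and~\ref{LemScales} we have $f_\tau(B,A)\geq\cM_\tau(B,A)$. Since the first subsequence was arbitrary, the lower bound follows.
\end{proof}

\subsubsection{Well separated walls}
A pair of regions $(B,A)$ is \emph{$u$-separated} if $A=B$ has no walls, or if the following holds. The walls $y_i$ of $B$ and $x_i$ of $A$ are equal in number, and $B$ lies on the same side of $y_i$ as $A$ does of $x_i$. Moreover, $(0,1]$ can be partitioned into intervals such that the $i$-th one contains $y_i$ and $[x_i-u,x_i+u]$ in its interior.

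\begin{lem}\label{LemSeparated}
If $(B,A)$ is $u$-separated, then $X_{un}(B_n,A_n)/n$ converges in probability to $u\sum_i\cE((x_i-y_i)/u)$. This is the cost of a glide from $B$ to $A$.
\end{lem}
\begin{proof}
Delete the gates outside the backwards cones of the walls of $A_n$. The state becomes a tensor product over the intervals of the partition. Up to a shift of the walls by $O(1)$, the $i$-th factor has the spectrum that defines $Y_{un}(\lfloor(x_i-y_i)n\rfloor)$. This holds for both orientations, because the two sides of a pure state have the same spectrum. The variable $-\log\lambda_K$ is additive under tensor products. By Lemma~\ref{LemSchmidt}(b), it differs from $X$ by $O(\log n)$ in $L^1$. Now apply Proposition~\ref{PropTension}.
\end{proof}

\subsubsection{The composition law}
\begin{lem}\label{LemProperties}
The function \eqref{eqf} has the following properties.
\begin{itemize}
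\item[(a)] $f_\tau(B,A)\geq|A\sd B|$, and $|f_\tau(B,A)-f_\tau(\tilde B,\tilde A)|\leq|A\sd\tilde A|+|B\sd\tilde B|$.
\item[(b)] For all $\tau,B,A$ there is a region $D$ with $\max\{|A\sd D|,\tau N(D)\}\leq f_\tau(B,A)/\kappa$.
\item[(c)] $f_u(B,A)\geq\cM_u(B,A)$ if $(B,A)$ is $u$-separated.
\item[(d)] $f_{\tau_1+\tau_2}(B,A)=\inf_C\{f_{\tau_1}(B,C)+f_{\tau_2}(C,A)\}$.
\end{itemize}
\end{lem}
\begin{proof}
All limits are taken along the chosen subsequence. For $\delta>0$, the probability that $X_{\tau n}(B_n,A_n)\leq(f_\tau(B,A)+\delta)n$ stays bounded away from zero. With $-\delta$ in place of $\delta$, it tends to zero.

By the first of these facts and \eqref{eqPurity}, we have $z_{\tau n}(B_n,A_n)\geq d^{-f_\tau(B,A)n-o(n)}$. So (a) follows from Lemma~\ref{LemAveraged}(a) and \eqref{eqLip}. Part (b) follows from Lemma~\ref{LemAveraged}(b), because the regions with a bounded number of walls form a compact set for the distance $|C\sd\tilde C|$. Part (c) follows from Lemma~\ref{LemSeparated}.

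For (d), let $\psi=(1\otimes U_{\tau_1n})\Phi$ and $R=B_n'$. The inequality $\leq$ follows from Proposition~\ref{PropUpper}, since the two summands there are independent. For the converse, apply Proposition~\ref{PropLower} with $\ell=\theta n$, $\ell+t=\tau_2n$, and
$$
a_I=(f_{\tau_1}(B,I)-\delta)n,\qquad b_J=(f_{\tau_2}(J,A)-2\theta N(A)-\delta)n .
$$
Again we may take $\e\to0$. By (a), $|I\sd J|+f_{\tau_2}(J,A)\geq f_{\tau_2}(I,A)$. Hence
$$
f_{\tau_1+\tau_2}(B,A)\geq\inf_C\{f_{\tau_1}(B,C)+f_{\tau_2}(C,A)\}-2\theta N(A)-\frac{C_0}{m\theta}-3\delta .
$$
Let $\delta\to0$ and $m\to\infty$, and then $\theta\to0$.
\end{proof}

\subsubsection{Separation of scales}
The intermediate regions in (d) may have many walls close together, and for such regions we have no formula for $f$. The last step finds a time scale on which they can be neglected.

\begin{lem}\label{LemScales}
Any function $f$ with values in $[0,1]$ and properties (a)--(d) satisfies $f_\tau(B,A)\geq\cM_\tau(B,A)$.
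\end{lem}
\begin{proof}
Fix $\e\in(0,1)$ and put $N_0=\max\{N(A),N(B),1\}$. Choose an integer $N_1$, then $\delta>0$ with $1/\delta$ an integer, and an integer $G$, such that
\begin{equation}\label{eqParameters}
\sum_{N=N_0}^{N_1}\frac\e N>\frac2{\kappa\tau},\qquad64N_1(1+\tau)\delta\leq\e,\qquad G\geq\frac{N_1(N_1+1)}\e .
\end{equation}
Set $k=\delta^{-2G-1}$ and $h=\tau/k$. By (d), there are regions $C_0=B,C_1,\dots,C_k=A$ with
\begin{equation}\label{eqFine}
\sum_{j=1}^kf_h(C_{j-1},C_j)\leq f_\tau(B,A)+\e\leq2 .
\end{equation}

\emph{Step 1: the number of walls.} Put $\nu_j=f_h(C_{j-1},C_j)/(\kappa h)$. By (b), there are regions $D_j$ with $N(D_j)\leq\nu_j$ and $|C_j\sd D_j|\leq\nu_jh$. Let $\pi(N)$ be the fraction of indices $j\in\{1,\dots,k\}$ with $\nu_j>N$. The sum $\sum_{N\geq1}\pi(N)$ is at most the average of the $\nu_j$, which is at most $2/(\kappa\tau)$. By \eqref{eqParameters}, some $N\in[N_0,N_1]$ has $\pi(N)\leq\e/N$. Fix this $N$.

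\emph{Step 2: the scale.} If $\nu_j\leq N$, the walls of $D_j$ cut $(0,1]$ into at most $N+1$ \emph{pieces}. For $u=\tau\delta^{2g}$ with $g=1,\dots,G$, the ranges $[\delta u,u/\delta)$ are disjoint. Hence, for one such $u$, at most a fraction $(N+1)/G\leq\e/N$ of the indices have $\nu_j\leq N$ and a piece with length in $[\delta u,u/\delta)$. Fix this $u$. Note that $h\leq\delta u$ and that $u/h$ is an integer dividing $k$.

Call $j$ \emph{good} if $\nu_j\leq N$ and $D_j$ has no such piece. At most a fraction $2\e/N$ of the indices are not good. For a good $j$, every piece is either short (of length less than $\delta u$) or long (of length at least $u/\delta$). Some piece is long, because $(N+1)\delta u<1$. Merge each maximal run of short pieces into an adjacent long piece. This gives a region $\tilde D_j$ with at most $N$ walls and only long pieces, such that
\begin{equation}\label{eqCleaning}
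|C_j\sd\tilde D_j|\leq Nh+(N+1)\delta u\leq3N\delta u .
\end{equation}

\emph{Step 3: coarsening in time.} Choose a residue class modulo $u/h$ in $\{1,\dots,k\}$ in which at most a fraction $2\e/N$ of the indices are not good. The class has $\tau/u$ elements. Consider the sequence that consists of $B$ at time $0$, the regions $\tilde D_j$ at the times $jh$ for the good $j<k$ in this class, and $A$ at time $\tau$. Denote its terms by $E_0,E_1,\dots$, let $\tau_i$ be the duration of the $i$-th step, and put $e_i=f_{\tau_i}(E_{i-1},E_i)$. By (a), (d), \eqref{eqFine} and \eqref{eqCleaning},
\begin{equation}\label{eqCoarse}
\sum_ie_i\leq f_\tau(B,A)+\e+6N\delta\tau\leq f_\tau(B,A)+2\e\leq3 .
\end{equation}

Call a step \emph{clean} if it is neither the first nor the last, $\tau_i=u$, and $e_i\leq u/(10\delta)$. We bound the total duration of the other steps. A step that skips $q\geq1$ indices of the class lasts at most $2qu$, so these steps last at most $4\e\tau/N$ in total. The first and the last step, if they skip nothing, last at most $u$ each. By \eqref{eqCoarse}, the steps with $\tau_i=u$ and $e_i>u/(10\delta)$ last at most $30\delta$ in total.

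\emph{Step 4: comparison with $\cM$.} Consider a clean step and put $a=u/\delta$. All pieces of $E_{i-1}$ and $E_i$ have length at least $a$, and $|E_{i-1}\sd E_i|\leq a/10$ by (a). So every wall of either region has a wall of the other region, with the same orientation, within distance $a/9$, and that wall is unique. Cut $(0,1]$ halfway between consecutive walls of $E_{i-1}$. Since $a/2-a/9>u$, the pair is $u$-separated. (If there are no walls, the two regions coincide because $a\leq1$.) By (c), we get $\cM_{\tau_i}(E_{i-1},E_i)\leq e_i$.

For any other step, \eqref{eqM} and (a) give $\cM_{\tau_i}(E_{i-1},E_i)\leq e_i+N\tau_i$. Summing over all steps, and using $u\leq\tau\delta$ and \eqref{eqParameters}, we find
$$
\cM_\tau(B,A)\leq\sum_ie_i+N\Big(\frac{4\e\tau}N+2u+30\delta\Big)\leq f_\tau(B,A)+3\e+4\e\tau .
$$
Since $\e$ is arbitrary, the lemma follows.
\end{proof}

\section{The line tension and the butterfly velocity}\label{SectButterfly}
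The support of an evolved local operator grows at the speed $v_B$~\cite{NVH,KRPS}. It was argued in~\cite{JHN} that this speed can be read off from the line tension. We confirm this for the von Neumann entropy.

\begin{thm}\label{ThmButterfly}
We have $\cE(v)=|v|$ if and only if $|v|\geq v_B$. Moreover,
\begin{equation}
\log\frac{d^2+1}{2d}\leq v_E\leq\frac{d^2-1}{d^2+1}.
\end{equation}
\end{thm}
\begin{proof}
Let $v\geq0$, and let $t$ and $x=vt+O(1)\geq0$ be even. Let $B\subset A$ be the sets that define $Y_t(x)$, and put $z=z_t(B,A)$. The single wall in \eqref{eqWalls} makes exactly $t$ steps. If $\xi$ is its displacement, then $|A_0\sd B|=|x+\xi|\geq a(x+\xi)$ for $a\in[0,1]$. Thus $z\leq d^{-ax}\big(w(d^a+d^{-a})\big)^t$, and \eqref{eqPurity} gives
\begin{equation}
\cE(v)\geq av+\log\frac{d+d^{-1}}{d^a+d^{-a}},\qquad0\leq a\leq1 .
\end{equation}
Taking $a=0$ gives the lower bound on $v_E$. At $a=1$ the right-hand side equals $v$ and has derivative $v-v_B$ in $a$. Hence $\cE(v)>v$ for $v<v_B$.

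Now let $v>v_B$. The wall of $A$ follows a left path, whose drift is $-v_B$. By the first expression in \eqref{eqWalls}, we get $d^xz\geq\Pb(B\subset A_0)\to1$.

Let $\rho$ be the reduced state on $B'\cup A$, with eigenvalues $\lambda_k$. Its marginal on $A$ is maximally mixed. So the average of $P\rho P^*$ over the $d^{2|B|}$ strings $P$ on $B'$ is $d^{-|A|-|B|}$ times the identity. Keeping only the identity string, we find $\lambda_1\leq d^{|B|-|A|}=d^{-x}$. For $k>2d^x$ we also have $d^x\lambda_k<1/2$. By \eqref{eqPurityIdentity},
\begin{equation}
\Pb(K>2d^x)\leq2\,\E\sum_k\lambda_k(1-d^x\lambda_k)=2(1-d^xz)\to0 .
\end{equation}
Hence $\cE(v)=v$ for $v>v_B$, and by continuity also for $v=v_B$. Finally, $\cE$ is even and convex, so $v_E=\cE(0)\leq\cE(v_B)=v_B$.
\end{proof}

\appendix
\section{Standard facts}

\begin{lem}\label{LemSchmidt}
Let $\Psi$ be a bipartite unit vector with reduced state $\rho$, Schmidt rank $k_0$ and entropy $S$. Let $K$ and $X=\log K$ be as in Section~\ref{SectRelation}.\\
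(a) The sum $\lambda_1+\dots+\lambda_k$ is the maximum of $|\langle\varphi,\Psi\rangle|^2$ over unit vectors $\varphi$ of Schmidt rank at most $k$. It is also the maximum of $\tr\Pi\rho$ over projections $\Pi$ of rank at most $k$.\\
(b) The variable $-\log\lambda_K-X$ is nonnegative, and its mean $S-\E X$ is at most $\log(1+\ln k_0)$.
\end{lem}
Part (a) consists of the theorems of Eckart-Young and Ky Fan. Part (b) follows from $\lambda_k\leq1/k$ and Jensen's inequality, which gives $\sum_k\lambda_k\log\frac1{k\lambda_k}\leq\log\sum_{k\leq k_0}\frac1k$.

For random vectors with $\log k_0=O(n)$, part (b) says that $S=\E[X\mid\Psi]+O(\log n)$. Since $X/n$ is bounded, asymptotic upper and lower bounds on $X/n$ in probability then carry over to $S/n$.

\begin{lem}\label{LemStrings}
The kernel $p_t$ is that of the following Markov chain: each gate fixes the pair of identity letters, and replaces any other pair by a uniformly chosen pair other than the identities. For $t\geq2$, the law of $U_t$ is invariant under multiplication by a string on either side, and
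$$
\E\big[c_{U_t}(P,Q)\,\overline{c_{U_t}(P',Q')}\big]=0\quad\text{unless}\quad(P,Q)=(P',Q').
$$
\end{lem}
The first statement is Schur orthogonality for the action of $U(d^2)$ on traceless matrices, applied gate by gate; see~\cite{ODP,HL,NVH}. For $t\geq2$ every site is touched by a gate, and that gate absorbs a letter at the site. This gives the invariance. Orthogonality follows from the invariance, because conjugation by strings acts on distinct strings through distinct characters.

\end{document}
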